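\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1}}

\title{Resonance windows in kink-antikink collisions for scalar fields in dimension $1+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the collision of a kink and an antikink for a scalar field with a double-well potential. Simulations have long shown that the pair can separate, fall back, and leave for good only after a further collision, and that this happens on a sequence of intervals of speeds called resonance windows. We prove that the phenomenon occurs for the field equation. For every $N$ we construct a smooth double-well potential with $N$ windows having the same number of bounces, interlaced with $N$ windows having more than $N$ additional bounces. In all of them the pair escapes to infinity at almost its incoming speed.
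\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
The equation studied in this paper is
\begin{equation}\label{eq:csf}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
Its conserved energy is $E(\phi)=\frac12\int\phi_t^2+E_p(\phi)$, where $E_p(\phi)=\int(\frac12\phi_x^2+W(\phi))$. The potential $W\ge0$ is smooth and stays away from zero at infinity. It has exactly two zeros, both non-degenerate, which we place at $0$ and $6\pi$. The \emph{kink} $H$ is an increasing solution of $H'=\sqrt{2W(H)}$ joining them, and its mass is $M:=E_p(H)=\int_0^{6\pi}\sqrt{2W}$.

Let $0<v<1$ and $\gamma:=(1-v^2)^{-1/2}$. By the results of Chen and Jendrej \cite[Theorems 1.3 and 1.5]{CJ}, with time reversed, there is a unique solution $\phi_v$ for which
\[
\phi_v(t,x)-H(\gamma(x+vt))-H(\gamma(-x+vt))
\]
and its time derivative tend to $0$ exponentially in $H^1\times L^2$ as $t\to-\infty$. It is global and smooth, and by uniqueness it is even in $x$. The \emph{collision problem}, listed as open in \cite{CJ}, asks what $\phi_v$ does at later times. We record the outcome as follows.

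\begin{definition}
The \emph{number of bounces} $n(\phi)$ is the supremum of the integers $k$ for which there are times $t_1<t_1'<\dots<t_k<t_k'$ with $\phi(t_i,0)<\pi$ and $\phi(t_i',0)>3\pi$. With $X(t):=\inf\{x\ge0:\phi(t,x)\ge3\pi\}$, the \emph{lower and upper exit speeds} are
\[
v_-(\phi):=\liminf_{t\to\infty}X(t)/t,\qquad v_+(\phi):=\limsup_{t\to\infty}X(t)/t .
\]
\end{definition}

We use the following potentials. Given $m\in[\frac32,2]$, fix a smooth $W_0$ which equals $1-\cos\phi$ outside a compact subset of $(4\pi,6\pi)$, is positive on $(4\pi,6\pi)$, and satisfies $\int_{4\pi}^{6\pi}\sqrt{2W_0}=8(m-1)$. Fix smooth $U_1,U_2:\R\to[0,1]$ such that:
\begin{itemize}
\item $U_1=0$ near $\{0,4\pi,6\pi\}$, and $1-U_1$ is supported in $(-\pi,\pi)\cup(3\pi,7\pi)$;
\item $U_2=1$ near $4\pi$, and $U_2$ is supported in $(3\pi,5\pi)$.
\end{itemize}
For small $\ep>0$ set
\begin{equation}\label{eq:W}
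W:=W_0+8\ep U_1+8\mu U_2,\qquad \ell:=\log(1/\ep),\quad \Lambda:=\ell^3,\quad \mu:=\Lambda\ep .
\end{equation}
The kink of $W$ is made of three \emph{subkinks}, held together by the false vacua $2\pi$ and $4\pi$. The first bond is soft and provides an internal vibration. The second is much stiffer.

\subsection{Statement of the results and comments}
Our main result is the existence of resonance windows.

\begin{theorem}\label{thm:main}
There exist $m\in[\frac32,2]$ and an even integer $n_0\ge2$ with the following property. For every $N$ and all sufficiently small $\ep$, equation \eqref{eq:csf} with the potential \eqref{eq:W} has non-empty open intervals of speeds
\[
J_1<J_1'<J_2<J_2'<\dots<J_N<J_N'
\]
such that $n(\phi_v)=n_0$ on each $J_j$, while on each $J_j'$ the number $n(\phi_v)$ is a finite constant greater than $n_0+N$. For $v$ in any of these intervals,
\[
(1-1/N)\,v\le v_-(\phi_v)\le v_+(\phi_v)\le(1+1/N)\,v .
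\]
\end{theorem}

The speeds in question are $v=\sqrt\ep\,\nu$ with $\nu$ of order one. In the time $s=\sqrt\ep\,t$, the position $y$ of the leading subkink and the position $Y$ of the two others obey, as $\ep\to0$, the \emph{limit system}
\begin{equation}\label{eq:ode}
y''=-\e^{-2y}+V'(r),\qquad mY''=-V'(r),\qquad r:=Y-y,\qquad V(r):=\e^{-r}+r-1 .
\end{equation}
Here $y$ can reach $-\infty$ in finite time. We call this a \emph{bounce}, and continue the solution by reflecting $\e^y$ at $0$, see Section~\ref{sec:ode}. Let $\Gamma_\nu$ be the solution arriving from infinity at speed $\nu$ with no internal vibration, and let $n(\nu)\le\infty$ be its number of bounces. If $n(\nu)<\infty$, the centre of mass of $\Gamma_\nu$ has an exit speed $\sigma(\nu)\ge0$.

A speed $\nu$ is \emph{reversible} if $\Gamma_\nu$ is even with respect to some time, in which case $\sigma(\nu)=\nu$. A \emph{threshold of level $a$} is a pair $(\nu_c,J)$, where $n(\nu_c)=a<\infty$ and $J$ is an open interval with endpoint $\nu_c$ on which $n>a$.

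\begin{theorem}\label{thm:ode}
For some $m\in[\frac32,2]$ the limit system has a threshold. If $(\nu_c,J)$ is any threshold, of level $a$, then $J$ contains a monotone sequence of reversible speeds $\nu_j\to\nu_c$ with $n(\nu_j)=2a$. Between $\nu_j$ and $\nu_{j+1}$ there are thresholds of arbitrarily high level, and reversible speeds with arbitrarily large $n$.
\end{theorem}

Every window of the limit system survives in the field equation, for all time.

\begin{theorem}\label{thm:pde}
Let $m\in[\frac32,2]$ and $\delta>0$. Let $I\subset(0,\infty)$ be a compact interval on which $n(\nu)<\infty$ and $\sigma(\nu)>0$. If $\ep$ is small enough, then for all $\nu\in I$ and $v=\sqrt\ep\,\nu$,
\[
n(\phi_v)=n(\nu),\qquad \sqrt\ep\,(\sigma(\nu)-\delta)\le v_-(\phi_v)\le v_+(\phi_v)\le\sqrt\ep\,(\nu+\delta).
\]
For all large $t$, $\phi_v(t)$ is within $O(\sqrt\ep)$ in $H^1$ of a configuration of three subkinks near $X(t)$ and their mirror images.
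\end{theorem}

\begin{remark}
The windows $J_j$ arise by resonant energy exchange. After a first collision, consisting of $n_0/2$ bounces, the kinks recede. They come to rest far apart, with essentially all the initial kinetic energy stored in their internal vibration. They then fall back, and the second collision gives this energy back. See Lemma~\ref{lem:rev} and Proposition~\ref{prop:conv}.
\end{remark}

\begin{remark}
Theorem~\ref{thm:ode} applies again at each new threshold, so the windows of the limit system form an infinite nested hierarchy. By Theorem~\ref{thm:pde}, any finite part of it occurs for \eqref{eq:csf}.
\end{remark}

\begin{remark}
The potential is designed for the purpose and depends on $N$, and the value of $m$ is not explicit. We prove nothing about the $\phi^4$ model. We also do not prove that the pair is captured forever at some speeds between the windows.
\end{remark}

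\subsection{Comparison with previous works}
Resonance windows were described, and explained by the exchange of energy with an internal mode, by Campbell, Schonfeld and Wingate \cite{CSW}. Their nested structure was observed in \cite{AOM}. Kinks made of subkinks were simulated in \cite{CPS,DGPRS}. Goodman and Haberman \cite{GH} analysed a collective coordinate model by formal asymptotics, and Gomide, Guardia and Seara \cite{GGS} obtained rigorous results on the critical velocity in an ODE model of kink-defect interaction. We know of no earlier proof that windows exist for a field equation.

Rigorous work on the equation itself treats kinks which never overlap: the multikinks of \cite{CJ}, the strongly interacting pairs and clusters of \cite{JKL,JL}, and Moutinho's slow repulsive collisions of two $\phi^6$ kinks \cite{Mou}. For gKdV, a single nearly elastic collision was described by Martel and Merle \cite{MM}.

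Several ideas below are borrowed. The sum of a sine-Gordon kink and antikink parametrises an exact solution, a fact exploited in \cite{MORW}. Our modulation analysis follows \cite{JKL,JL}, and the localised momentum correction of the energy is in the tradition of \cite{MMT} and \cite{CJ}. The study of the limit system is modelled on Moser's treatment of the Sitnikov problem \cite{Moser} and uses a theorem of McGehee \cite{McG}. The escape argument combines the improved stress tensor of \cite{CCJ} with the classical device of touching a function by parabolas.

\section{Composite kinks and their coercivity properties}
We write $O^*(\ep^p)$ for a quantity bounded by $C\ep^p\ell^C$. Dots denote derivatives in $t$. The symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\R)$. Throughout, $\ep$ is small depending on all the constants previously fixed.

\subsection{The ansatz}
Let $K_1=K_2:=4\arctan\e^x$. Let $4\pi+K_3$ be the kink of $W_0$ from $4\pi$ to $6\pi$ for which $K_3=K_1$ near $-\infty$. Then $\|K_k'\|^2=8m_k$, with $(m_1,m_2,m_3):=(1,1,m-1)$. For $\boldsymbol a=(a_1,a_2,a_3)$ set
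\[
S(\boldsymbol a;x):=\sum_{k=1}^3\big(K_k(x-a_k)+K_k(-x-a_k)\big),\qquad S_k:=\partial_{a_k}S,\quad S_{kk}:=\partial^2_{a_k}S .
\]
We allow $a_1$ to change sign. The term $k=1$ equals $P:=2\pi-4\arctan(\sinh a_1/\cosh x)$. When $\sinh a_1=t$, this is a classical solution of the sine-Gordon equation, of energy $16$. Hence, with
\[
\zeta:=\cosh^{-2}a_1,\qquad G:=\tfrac1{16}\|S_1\|^2=1+\frac{2a_1}{\sinh 2a_1}\in[1,2],
\]
we have
\begin{equation}\label{eq:P}
P_{xx}-\sin P=\zeta\,(S_{11}-\tanh a_1\,S_1),\qquad \int\big(\tfrac12P_x^2+1-\cos P\big)+8G\zeta=16 .
\end{equation}
Note that $|G-1|+|\la S_{11},S_1\ra|\lesssim\zeta^{1/2}$. We introduce the variables
\begin{gather*}
z:=\sqrt\ep\sinh a_1,\qquad y:=\log(\sqrt\ep\cosh a_1),\qquad y_2:=a_2-\tfrac32\log(4/\ep),\qquad \xi:=a_3-a_2-\log(4/\mu),\\
r:=y_2-y,\qquad q:=z\e^{-y_2},\qquad Y:=y_2+(1-\tfrac1m)\xi,\qquad Z:=\frac{y+mY}{m+1}.
\end{gather*}
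Thus $\zeta=\ep\e^{-2y}=\ep/(\ep+z^2)$, $q=\tanh a_1\,\e^{-r}$ and $a_2-|a_1|=r+\log(4/\ep)+O(\zeta)$. The variable $r$ differs from $Y-y$ by $O(\xi)$, which will be negligible. We work in the set
\[
\cA(C_1):=\{\boldsymbol a:\ y_2\ge-C_1,\ -C_1\le r\le C_1\ell,\ |\xi|\le C_1,\ a_1\ge-\ell\}.
\]

\subsection{Interactions}
Set $D:=S_{xx}-W'(S)-(P_{xx}-\sin P)$.

\begin{lemma}\label{lem:int}
The following estimates hold on $\cA(C_1)$.

\noindent{\rm(i)} The quantities $\|D\|$ and $\|\partial_{\boldsymbol a}D\|$ are $O^*(\ep)$. So are $\la S_j,S_k\ra$ and $\la S_{jj},S_k\ra$ for $j\ne k$, and $\|S_k\|^2-16m_k$ and $\la S_{kk},S_k\ra$ for $k=2,3$.

\noindent{\rm(ii)} We have $\la D,S_1\ra=O(\mu)$ and
\begin{align*}
\tfrac1{16}\la D,S_1\ra&=\ep V'(r)+O(\mu\zeta^{1/4}+\ep^{4/3})\quad\text{if }a_1\ge0,\\
\tfrac1{16}\la D,S_2\ra&=\ep(q-1)+\mu V'(\xi)+O(\ep^{4/3}),\qquad
\tfrac1{16}\la D,S_3\ra=-\mu V'(\xi)+O(\ep^{4/3}).
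\end{align*}
{\rm(iii)} There is a constant $c_\ep$ such that
\[
E_p(S)+8G\zeta=c_\ep+16\big(\ep V(r)+\mu V(\xi)+\mu(a_1)_-\big)+O\big(\mu\zeta^{1/4}+\mu\mathbf 1_{a_1<0}+\ep^{4/3}\big).
\]
\end{lemma}

\begin{proof}
Let $U:=W-W_0$ and write $D=D_0-U'(S)$. Let $d:=\min(a_2-|a_1|,a_3-a_2)$, so that $\e^{-d}\lesssim\mu$. By the equations of the $K_k$, the function $D_0$ is $-W_0'(S)$ plus the sum of the values of $W_0'$ on $P$ and on the four outer subkinks. It is therefore bounded, together with $\partial_{\boldsymbol a}D_0$, by products of the tails of two of these five functions. The function $U'(S)$ is $O(\mu)$ and is supported within a bounded distance of the points $\pm a_k$. This gives (i).

For (ii), let $\omega_k:=2\pi(k-1)$. Near $x=a_k$, the neighbours of the $k$-th subkink contribute the tails
\[
T_1=4\e^{x-a_2},\qquad T_2=-8\sinh a_1\,\e^{-x}+4\e^{x-a_3},\qquad T_3=-4\e^{a_2-x}.
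\]
Expanding $D_0$ to first order in these tails, and using $S_k=-K_k'(x-a_k)-K_k'(-x-a_k)$, we get
\[
\la D_0,S_k\ra=2\int\big[(W_0''(\omega_k+K_k)-1)K_k'\big](x-a_k)\,T_k(x)\,dx+O(\e^{-3d/2}).
\]
For $k=1$ we assume here $a_1\ge0$, and the mirror subkink causes a further error $O(\ep\zeta^{1/4})$. The bracket equals $K_k'''-K_k'$. Its integral against $\e^{-x}$ is $-8$, and so is its integral against $\e^x$ for $k\le2$. Thus $\frac1{16}\la D_0,S_k\ra$ has main term $-\ep\e^{-r}$, $\ep q-\mu\e^{-\xi}$, $\mu\e^{-\xi}$ for $k=1,2,3$. Next,
\[
-\la U'(S),S_k\ra=2\big(U(\omega_k+2\pi)-U(\omega_k)\big)+O^*(\ep^{2}),
\]
with a further error $O(\mu\zeta^{1/4})$ for $k=1$. The main terms are $16\ep$, $16(\mu-\ep)$, $-16\mu$. This proves (ii).

Let $E_p^0$ be the potential energy associated with $W_0$. For $k=2,3$ we have $\partial_{a_k}E_p^0(S)=-\la D_0,S_k\ra-\la P_{xx}-\sin P,S_k\ra$. The last term is $O((1+a_2-|a_1|)\e^{-a_2})$ by \eqref{eq:P}. Integrating from $a_3=\infty$, and then from $a_2=\infty$, gives
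\[
E_p^0(S)=E_p^0(P)+16m+16(\ep q+\mu\e^{-\xi})+O^*(\ep^{3/2}).
\]
Finally, adding up the lengths of the false vacuum regions gives
\[
\int U(S)=16\big(\ep(a_2-|a_1|)+\mu(a_3-a_2)+\mu(a_1)_-\big)+\text{const},
\]
up to the error allowed in (iii). We conclude by \eqref{eq:P}.
\end{proof}

\subsection{Modulation and coercivity}
By Lemma~\ref{lem:int}, the matrix $\la S_j,S_k\ra$ is uniformly positive. So by the implicit function theorem, an even solution which is $H^1$-close to $S(\cA(C_1))$ can be written as
\[
\phi=S(\boldsymbol a(t))+g(t),\qquad \la g,S_k\ra=0\quad(k=1,2,3),
\]
with $\boldsymbol a$ of class $C^2$. Differentiating the orthogonality conditions gives
\begin{equation}\label{eq:orth}
\la g_t,S_k\ra=-\dot a_k\la g,S_{kk}\ra .
\end{equation}
We set
\[
\cL:=-\partial_x^2+W''(S),\qquad Q:=\tfrac12\big(\|g_t\|^2+\la\cL g,g\ra\big),\qquad \fg^2:=\|g\|_{H^1}^2+\|g_t\|^2,\qquad w:=\dot a_1^2-\zeta .
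\]

The linearised operator at a single kink is coercive in $H^1$ on the orthogonal complement of the derivative of the kink \cite[Proposition 2.5]{CJ}. When $|a_1|$ exceeds a large constant, the six subkinks are well separated, and for even $g$ the three orthogonality conditions act on all six. The usual partition of unity then gives $\la\cL g,g\ra\gtrsim\|g\|_{H^1}^2$. For the remaining $a_1$, $\zeta$ is bounded below. Hence for $C_0$ large
\begin{equation}\label{eq:coer}
Q+C_0\zeta\|g\|^2\gtrsim\fg^2 .
\end{equation}

We expand the energy around $(S,S_t)$, using \eqref{eq:orth}, the bound $\|S_{xx}-W'(S)\|\lesssim\zeta+O^*(\ep)$, and Lemma~\ref{lem:int}. The result is
\begin{equation}\label{eq:energy}
\frac{E(\phi)-c_\ep}{16}=\frac{Gw}2+\frac12\sum_{k=2}^3m_k\dot a_k^2+\ep V(r)+\mu V(\xi)+\mu(a_1)_-+\frac Q{16}+O(\mathcal R),
\end{equation}
where
\[
\mathcal R:=\mu\zeta^{1/4}+\mu\mathbf 1_{a_1<0}+\ep^{4/3}+\big(\zeta+|\dot{\boldsymbol a}|^2+\|g\|_{H^1}^2\big)\|g\|_{H^1}+O^*(\ep)\big(\|g\|_{H^1}+|\dot{\boldsymbol a}|(|\dot a_2|+|\dot a_3|)\big).
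\]

Integrating $H'=\sqrt{2W(H)}$ shows that $H$ is $o(1)$-close in $H^1$ to a sum of the three subkinks at distances $\ell+O(1)$ and $\log(1/\mu)+O(1)$. Also $M=8(m+1)+O^*(\ep)$. Apply \eqref{eq:energy} and \eqref{eq:coer} to the state $H(x-b)+H(-x-b)$ at rest, and let $b\to\infty$. This gives $2M\ge c_\ep-O(\ep^{4/3})$. For the converse, take $r=\xi=0$ and $a_1\to\infty$ in Lemma~\ref{lem:int}(iii), and use that $H$ minimises $E_p$ among transitions from $0$ to $6\pi$. Therefore
\begin{equation}\label{eq:ce}
c_\ep=2M+O(\ep^{4/3}).
\end{equation}

\begin{lemma}\label{lem:sep}
Let $\phi$ be an even solution with $E(\phi)\le2M+C_2\ep$. Suppose that at some time $\boldsymbol a\in\cA(C_1)$, $a_1>0$, $y>0$ and $\|g\|_{H^1}$ is small. Then, as long as $y\ge0$, the decomposition persists and
\begin{equation}\label{eq:sep}
\fg^2+|\dot{\boldsymbol a}|^2+\ep V(r)+\mu V(\xi)\lesssim\ep,
\end{equation}
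with a constant depending only on $C_2$. Let $\omega$ be either $\operatorname{sgn}x$ or, if $y\ge\ell$, an odd function with $|\omega|\le1$ which equals $1$ for $x\ge a_1/4$. Then
\begin{equation}\label{eq:mom}
p_\omega:=-\int\omega\,\phi_t\phi_x\,dx=16(m+1)\dot Z+O(\ep).
\end{equation}
\end{lemma}

\begin{proof}
If $y\ge0$, then $\zeta\le\ep$, and \eqref{eq:sep} follows from \eqref{eq:coer}--\eqref{eq:ce}. It bounds $r$, $\xi$ and $g$, so the decomposition persists by continuity. For \eqref{eq:mom}, note that $\omega S_x=-\sum_kS_k+O_{L^2}(\sqrt\ep)$ and $\|\phi_t\|\lesssim\sqrt\ep$. Thus $p_\omega=\la\phi_t,\sum_kS_k\ra+O(\ep)=16\sum_km_k\dot a_k+O(\ep)$ by \eqref{eq:orth}.
\end{proof}

\section{The limit system}\label{sec:ode}
\subsection{Bounces and escape}
In this section $y,Y,r$ solve \eqref{eq:ode}. Put $u:=\e^{-2y}$, $z:=\e^y$, $\kappa:=m/(m+1)$ and
\[
Z:=y+\kappa r,\qquad\Pi:=(m+1)Z',\qquad \rho:=\big(r'^2+2V(r)/\kappa\big)^{1/2}.
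\]
The energy $h:=\frac12(y'^2+mY'^2-u)+V(r)$ is conserved, and we always assume $h>0$. We have
\begin{equation}\label{eq:Pi}
\Pi'=-u,\qquad r''=u-V'(r)/\kappa,\qquad|\rho'|\le u,\qquad 2h=\frac{\Pi^2}{m+1}+\kappa\rho^2-u,
\end{equation}
and also
\begin{equation}\label{eq:z}
z'^2=\Phi(z,Y,Y'):=1+2z^2\big(h-\tfrac m2Y'^2-V(Y-\log z)\big),\qquad mY''=z\e^{-Y}-1 .
\end{equation}
The function $\Phi$ is $C^1$ up to $z=0$, where it equals $1$. Near a bounce we follow the Lipschitz system \eqref{eq:z} with $z'=-\sqrt\Phi$ until $z=0$, and then with $z'=+\sqrt\Phi$. This rule is reversible in time. Between two consecutive bounces, $\Pi$ decreases from $+\infty$ to $-\infty$. We call its zero a \emph{turning time}.

\begin{lemma}\label{lem:flow}
Solutions are global, their bounces are isolated, and they depend continuously on the data and on $m$, as do the bounce times. If there is no bounce for $s\ge s_0$, then $y\to\infty$, $\rho$ converges, and $Z'$ decreases to some $\sigma\ge0$. If $\sigma>0$, then $Z-\sigma s$ converges, and nearby solutions also have no bounce for $s\ge s_0$ and have nearby exit speeds.
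\end{lemma}

\begin{proof}
On a bounded forward interval, $mY''\ge-1$ bounds $Y$ from below, and $z'^2\le1+2hz^2$ bounds $z$. So $Y''$ is bounded. Hence $\Phi$ is close to $1$ for small $z$, which separates the bounces. Continuous dependence follows from the construction.

By \eqref{eq:Pi}, $\Pi'\le2h-\Pi^2/(m+1)$. So if there is no bounce, $\Pi$ is bounded below and $\int^\infty u<\infty$. Then $\rho$ converges, $y'$ is bounded, $u\to0$, and $Z\to\infty$, which forces $\sigma\ge0$.

Let $\sigma>0$, and consider a nearby solution from a late time $s_1$ on. As long as $\int_{s_1}u$ is small, $Z'\ge\sigma/2$ and $r$ is bounded, so $\int_{s_1}u\lesssim\e^{-2Z(s_1)}$. This closes by continuity and gives the remaining claims.
\end{proof}

We call the escape \emph{hyperbolic} if $\sigma>0$ and \emph{parabolic} if $\sigma=0$.

For $\nu>0$ there is a unique solution $\Gamma_\nu$ such that $Z+\nu s$, $Z'+\nu$, $r$ and $r'$ are $O(\e^{2\nu s})$ as $s\to-\infty$. Indeed, the linear part $Z''=0$, $r''=-r/\kappa$ has a polynomially bounded propagator, so Duhamel's formula from $-\infty$ is a contraction in an exponentially weighted norm. This solution depends continuously on $(\nu,m)$ and has energy $\frac12(m+1)\nu^2$. It bounces at least once, since $\Pi<0$ initially. By Lemma~\ref{lem:flow}, the number $n(\nu)=n(\nu,m)$ is lower semicontinuous.

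\begin{lemma}\label{lem:rev}
Consider a continuous family of solutions, indexed by $\theta\in[0,1]$, with a continuously chosen bounce. Suppose that this bounce is the last one for $\theta=0$, but not for $\theta>0$. Let $s^*(\theta)$ be the turning time which follows it. Then the escape for $\theta=0$ is parabolic, and $r'(s^*(\theta))$ changes sign infinitely often as $\theta\to0$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:flow}. So for $\theta=0$ we have $\Pi\to0$ and $\rho\to\rho_\infty=(2h/\kappa)^{1/2}>0$. Fix a small $\delta$ and a late time $s_1$ at which $\Pi<\delta$. For small $\theta$ we have $\int_{s_1}^{s^*}u=\Pi(s_1)<\delta$. By \eqref{eq:Pi}, $\rho=\rho_\infty+O(\delta)$ and $u=O(\delta)$ on $[s_1,s^*]$. Therefore
\[
rr''-r'^2=ru-rV'(r)/\kappa-r'^2\le-c<0 ,
\]
and the point $(r,r')$ turns around the origin with angular velocity bounded below. The time $s^*$ is continuous in $\theta>0$ and tends to $\infty$ as $\theta\to0$. So the argument of $(r,r')(s^*)$ is continuous in $\theta$ and tends to $-\infty$.
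\end{proof}

If $r'=0$ at a turning time, then $y'=Y'=0$ and the solution is even with respect to that time. In particular:
\begin{equation}\label{eq:double}
\text{if $r'=0$ at the $b$-th turning time of $\Gamma_\nu$, then $\nu$ is reversible and $n(\nu)=2b$.}
\end{equation}
Thus, at a threshold $(\nu_c,J)$ of level $a$, reversible speeds in $J$ with $n=2a$ accumulate at $\nu_c$.

\subsection{Existence of a threshold}
\begin{lemma}\label{lem:fast}
Let $m\in[\frac32,2]$ and $m^*:=1+2/\sqrt5$. For $\nu$ large depending on $m$, we have $n(\nu,m)=2$ if $m<m^*$, and $n(\nu,m)=3$ if $m>m^*$.
\end{lemma}

\begin{proof}
Put $\hat y:=y+\log\nu$, $\hat r:=r+2\log\nu$ and $\hat Y:=\hat y+\hat r$. In the time $\nu s$,
\[
\hat y''=-\e^{-2\hat y}-\e^{-\hat r}+\nu^{-2},\qquad m\hat Y''=\e^{-\hat r}-\nu^{-2}.
\]
We say that the solution passes through the \emph{free state} $(p,\tilde p)$ if, at some time depending on $\nu$, we have $\hat y\to\infty$, $\hat r\to\infty$, $\hat Y=O(\log\nu)$ and $(\hat y',\hat Y')\to(p,\tilde p)$ as $\nu\to\infty$.

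In the original time, $\int_{-\infty}u\le u/\nu$ as long as $y'\le-\nu/2$. By \eqref{eq:Pi}, when $y$ reaches $0$ the solution is in the free state $(-1,-1)$, with $\hat r=2\log\nu+o(1)$.

Start from this state, or from a free state with $p<0$ and $p<\tilde p$. Then $\hat y$ reaches a large fixed level $R$ in time $O(\log\nu)$, while $\hat r$ stays large and the velocities change by $O(\e^{-2R})+o(1)$. After that, on bounded time intervals, the solution converges to one of $\hat y''=-\e^{-2\hat y}$, $\hat Y''=0$. For the latter, $\e^{\hat y}=\sinh(c|s|)/c$ with $c=|p|+O(\e^{-2R})$. Letting $R\to\infty$ slowly, we find the free state $(-p,\tilde p)$ after exactly one bounce.

From a free state with $p>0$ and $p>\tilde p$, the same argument applies with $\hat y$ and $\hat r$ exchanged. The limit is $\hat r''=\e^{-\hat r}/\kappa$ with constant total momentum. It gives the elastic collision of the masses $1$ and $m$, with no bounce.

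The successive free states are therefore
\[
(-1,-1),\quad(1,-1),\quad\Big(\frac{1-3m}{m+1},\frac{3-m}{m+1}\Big),\quad\Big(\frac{3m-1}{m+1},\frac{3-m}{m+1}\Big),\quad\Big(\frac{-5m^2+10m-1}{(m+1)^2},\frac{-m^2+10m-5}{(m+1)^2}\Big),
\]
with two bounces so far. In the last state $|p|<\tilde p$, and $p$ has the sign of $m^*-m$. If $m>m^*$, a third bounce changes the sign of $p$. In both cases we reach a free state with $0<p<\tilde p$.

At that time, in the original variables, $u=o(\nu^2)$ and $\Pi-m\rho=(m+1)\nu(p+o(1))$. We always have $(m+1)y'\ge\Pi-m\rho$. As long as $y'\ge p\nu/2$, the integral of $u$ is $o(\nu)$. By \eqref{eq:Pi} this inequality persists forever, and there is no further bounce.
\end{proof}

\begin{proposition}\label{prop:thr}
For some $m\in[\frac32,2]$ there is a threshold.
\end{proposition}

\begin{proof}
Suppose $n(\cdot,m)$ is constant for each $m\ne m^*$. Then $n(1,m)=2$ for $m<m^*$ and $n(1,m)=3$ for $m>m^*$. By semicontinuity, $a:=n(1,m^*)\le2$. Lemma~\ref{lem:rev}, with $m\ge m^*$ as the parameter, and \eqref{eq:double} give some $m>m^*$ with $n(1,m)=2a$. This is absurd, since $3$ is odd.

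So $n(\cdot,m)$ is non-constant for some $m\ne m^*$. Let $a$ be its minimum. A component of the open set $\{n>a\}$ has an endpoint in $(0,\infty)$, and this gives a threshold.
\end{proof}

\subsection{Separation of the windows}
We use the following form of \cite[Theorem 1]{McG}. Let $\mathrm{id}+(p_1,p_2)+O(|x|^3)$ be a real-analytic map defined near $0\in\R^2$, with $p_1,p_2$ homogeneous quadratic polynomials. Assume that for $x_1>0$
\[
p_1(x_1,0)<0,\qquad p_2(x_1,0)=0,\qquad \partial_{x_2}p_2(x_1,0)>0 .
\]
Then there is a sector $\{0\le x_1\le\delta,\ |x_2|\le\delta'x_1\}$ in which the points whose iterates stay in the sector and tend to $0$ form a graph over $[0,\delta]$, analytic over $(0,\delta]$.

\begin{proposition}\label{prop:area}
If $(\nu_c,J)$ is a threshold of level $a$, then $n(\nu)>2a$ for some $\nu\in J$.
\end{proposition}

\begin{proof}
Assume that $n\le2a$ on $J$. Then $n\equiv2a$ on $J$. Otherwise, since the value $2a$ is attained, $J$ would contain a threshold of level $a'\in(a,2a)$, and hence a speed with $n=2a'>2a$.

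Let $h$ be the energy of $\Gamma_{\nu_c}$. At this energy, the state at a bounce is a point $(Y,Y')\in\R^2$. Let $\mathcal D\subset\R^2$ be the closed set of states with no later bounce, and let $c^+\subset\mathcal D$ be the set of those which escape parabolically. Let $c^-$ be the image of $c^+$ under the time reversal $Y'\mapsto-Y'$.

\step{1} ($c^+$ is a $C^1$ Jordan curve). With $x:=\e^{-Z}$, the system becomes
\[
x'=-\frac{x\Pi}{m+1},\qquad \Pi'=-x^2\e^{2\kappa r},\qquad r''=x^2\e^{2\kappa r}-V'(r)/\kappa .
\]
It is analytic. At energy $h$ it has a periodic orbit with $x=\Pi=0$, to which all parabolic orbits converge. Use $(x,\Pi)$ as coordinates on the section $\{r'=0,\ r>0\}$. The return map is
\[
x\mapsto x-c_1x(\Pi+O_2),\qquad \Pi\mapsto\Pi-c_2x^2(1+O_1),
\]
where $c_1,c_2>0$ and $O_k:=O((|x|+|\Pi|)^k)$. Put $\beta:=(c_2/c_1)^{1/2}$. In the variables $x_1=x$, $x_2=\Pi-\beta x$, the quadratic part is $(-c_1x_1(\beta x_1+x_2),\,c_1\beta x_1x_2)$, so McGehee's theorem applies.

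We have
\begin{equation}\label{eq:Pix}
(\Pi^2)'=(m+1)\e^{2\kappa r}(x^2)'.
\end{equation}
So along a parabolic orbit staying near the periodic one, $\Pi$ and $x$ are comparable. The decrements of $\Pi^2$ and $x^2$ under the return map then have ratio $\beta^2(1+O(x))$. Summing, $\Pi=\beta x(1+O(x))$, and the orbit lies in the sector.

Hence these orbits meet the section in an analytic invariant graph over $x>0$, on which the return map is monotone and decreases $x$. The set of parabolic orbits is thus a circle. Each of them has a last bounce, by Lemma~\ref{lem:flow} in reversed time. The flow is $C^1$ up to a bounce, as one sees by taking $z$ as the independent variable in \eqref{eq:z}. This proves the claim.

\step{2} (every point of $c^-$ is a limit of states of $\Gamma_\nu$ at the bounce number $a+1$, with $\nu\in J$ tending to $\nu_c$). Let $x_*>0$ be small. Choose $s_1$ so late that $x\le x_*/2$ and $\Pi<x_*$ along $\Gamma_{\nu_c}$ for $s\ge s_1$. For $\nu$ near $\nu_c$, follow $\Gamma_\nu$ from $s_1$ while $x\le2x_*$. By \eqref{eq:Pix} and \eqref{eq:Pi}, $\Pi=O(x_*)$ and the orbit stays near the periodic one. So the value $x_k(\nu)$ of $x$ at the $k$-th passage through the section is continuous in $\nu$, and consecutive values differ by $O(x_*^2)$.

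For $\nu=\nu_c$ all the $x_k$ are less than $x_*$. For any fixed $\nu\in J$ near $\nu_c$, some $x_k$ exceeds $x_*$, because another bounce occurs. Moreover $Z$ is concave, so the maximum of $x_1,\dots,x_k$ is attained at an end. By the intermediate value theorem, for large $k$ there is $\nu_k\in J$ with $x_k(\nu_k)=x_*$ and $x\le x_*$ since the time $s_1$, and $\nu_k\to\nu_c$.

Any limit of the states at these passages has a past without bounces, which stays near the periodic orbit. This past is not hyperbolic, since otherwise $\Gamma_{\nu_k}$ would have no earlier bounce, by Lemma~\ref{lem:flow}. By Step 1 in reversed time, the limit is the point with $x=x_*$ on the incoming parabolic graph. Varying $x_*$ and following the flow to the next bounce proves the claim.

\step{3} (every orbit starting on $c^-$ has exactly $a$ bounces, counting the initial one). It has at most $a$, by Step 2 and semicontinuity. The time reversal of $\Gamma_{\nu_c}$ starts on $c^-$, has exactly $a$ bounces, and escapes hyperbolically.

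Suppose that the minimal number on $c^-$ is $a'<a$. Apply Lemma~\ref{lem:rev} along an arc of $c^-$. It gives two points whose orbits have opposite signs of $r'$ at the turning time following their bounce number $a'$. By Step 2, $r'$ at the turning time number $a+a'$ of $\Gamma_\nu$ takes both signs on $J$. This quantity is continuous on $J$, since $a+a'<2a$. So it vanishes somewhere, and there $n=2(a+a')>2a$ by \eqref{eq:double}. This contradicts our assumption.

\step{4} (area). Let $\mathcal T$ be the map from one bounce to the next. By Step 3, $c:=\mathcal T^{a-1}(c^-)$ is a $C^1$ Jordan curve contained in $\mathcal D$. It passes through a hyperbolic state, so $c\not\subset c^+$.

The map $\mathcal T$ preserves $\oint Y'\,dY$. Indeed, this is the Poincar\'e--Cartan invariant divided by $m$ on the sections $\{z=z_0\}$ of the energy level, and we may let $z_0\to0$. Hence $c$, $c^-$ and $c^+$ enclose the same area.

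By Lemma~\ref{lem:flow}, $\partial\mathcal D\subset c^+$. So the exterior of $c^+$ is either contained in $\mathcal D$ or disjoint from it. Start from $(Y_0,0)$ with $Y_0$ large. For $s\le\pi$, $z$ is bounded and $r\ge Y_0-C$, so
\[
z''=z\big(V'(r)+2h-mY'^2-2V(r)\big)\le-2z .
\]
Thus $z$ vanishes again, and $(Y_0,0)\notin\mathcal D$. It follows that $c$ lies in the closed domain bounded by $c^+$ and meets its interior. It then encloses a smaller area, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ode}]
The first claim is Proposition~\ref{prop:thr}. Let $(\nu_c,J)$ be a threshold of level $a$. By Lemma~\ref{lem:rev}, \eqref{eq:double} and Proposition~\ref{prop:area}, applied to smaller and smaller $J$, we can choose reversible speeds $\nu_j\to\nu_c$ with $n(\nu_j)=2a$, separated by speeds with $n>2a$.

A component of $\{n>2a\}$ between $\nu_j$ and $\nu_{j+1}$ gives a threshold, whose level exceeds $a$ because it lies in $J$. Repeating the argument inside this component gives thresholds of arbitrarily high level, and reversible speeds with twice as many bounces.
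\end{proof}

\section{Proofs of the main results}
From now on $m$ is fixed and $\phi=\phi_v$, where $v=\sqrt\ep\,\nu$ and $\nu$ lies in a fixed compact subset of $(0,\infty)$. Primes on $z,y,Y,\xi,q$ denote derivatives in $s=\sqrt\ep\,t+\text{const}$. Since $E(\phi)=2M\gamma$,
\begin{equation}\label{eq:h}
E(\phi)-2M=16\ep h+O^*(\ep^2),\qquad h:=\tfrac12(m+1)\nu^2 .
\end{equation}
We use the densities
\[
\fe:=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad\mathfrak p:=-\phi_t\phi_x,\qquad\mathfrak s:=\fe-2W(\phi),
\]
which satisfy $\partial_t\fe=-\partial_x\mathfrak p$ and $\partial_t\mathfrak p=-\partial_x\mathfrak s$.

\subsection{The incoming solution}
The estimates of \cite{CJ} are not uniform in $\ep$. The next lemma uses only their qualitative content.

\begin{lemma}\label{lem:in}
There is a first time $t_0$ at which $Z=100\ell$. Lemma~\ref{lem:sep} applies on $(-\infty,t_0]$, and at $t_0$
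\[
\dot Z=-v+O(\ep),\qquad \fg^2+\sum_k(\dot a_k-\dot Z)^2+\ep V(r)+\mu V(\xi)\lesssim\ep^{4/3}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:sep} applies near $t=-\infty$, hence as long as $Z\ge100\ell$. In this range $Z\le a_1\le2Z$. Let $\omega:=\chi_0(x/a_1)$, where $\chi_0$ is smooth, odd, increasing, and equal to $1$ on $[\frac14,\infty)$. Set $\Delta:=v\,|p_\omega+2M\gamma v|$. It tends to $0$ exponentially as $t\to-\infty$.

Put $B_0:=\frac12\gamma^{-2}\phi_x^2+W(\phi)$. Since $2M\gamma(1-v^2)=2M/\gamma$,
\[
\Delta+2M/\gamma\ge E(\phi)+vp_\omega\ge\int\Big(\tfrac12(\phi_t-v\omega\phi_x)^2+B_0\Big).
\]
Let $\vartheta(x):=\min(1,\e^{-(|x|-a_1/4)/4})$ and $\Theta(\phi):=\int_0^\phi\sqrt{2W}$. Then $B_0\ge\gamma^{-1}|\partial_x\Theta(\phi)|$. Integrating by parts on each half-line,
\[
\int(1-\vartheta)B_0\ge\frac{2M}\gamma-\frac14\int\vartheta\,|\Theta(\phi)|\ge\frac{2M}\gamma-\frac12\int\vartheta B_0-C\e^{-a_1/16}.
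\]
In the last step we used that $\phi$ is small for $|x|\le a_1/2$, so that $|\Theta(\phi)|\le2W(\phi)$ there. Combining the two inequalities gives $\int_{|x|\le a_1/4}\fe\lesssim\Delta+\e^{-a_1/16}$. Since $\dot p_\omega=\int(\omega_x\mathfrak s+\omega_t\mathfrak p)$, we obtain
\[
|\dot\Delta|\lesssim\frac vZ\big(\Delta+\e^{-Z/16}\big).
\]
As long as $\Delta\le\ep^{3/2}$, \eqref{eq:mom} gives $\dot Z=-v+O(\ep)$. We may then use $Z$ as the variable, and $\frac{d}{dZ}(Z^C\Delta)\ge-CZ^{C-1}\e^{-Z/16}$ for some constant $C$. Integrating from $Z=\infty$ gives $\Delta\lesssim\e^{-Z/16}\le\ep^6$.

Thus $\dot Z=-v+O(\ep)$ until $Z=100\ell$. At that time the centre of mass carries the energy \eqref{eq:h} up to $O(\ep^{3/2})$. The last claim follows from \eqref{eq:coer}--\eqref{eq:ce}.
\end{proof}

\subsection{Energy estimates}
We work on an interval $[t_0,t_1]$ on which the decomposition holds and
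\begin{equation}\label{eq:H}
\boldsymbol a\in\cA(C_1),\qquad|\dot a_2|+|\dot a_3|\le C_1\sqrt\ep,\qquad \sqrt\ep\,(t_1-t_0)\le C_1\ell,\qquad\int_{t_0}^{t_1}\Big(\frac{|\dot{\boldsymbol a}|}\ell+\zeta\Big)dt\le C_1 .
\end{equation}
Here $C_1$ is an arbitrary constant, on which other constants may depend. Put $\alpha_1:=\ddot a_1+\zeta\tanh a_1$, $\alpha_k:=\ddot a_k$ for $k=2,3$, and $\eta:=\ep^{1/12}$.

\begin{lemma}\label{lem:energy}
Under \eqref{eq:H} we have $\fg\le\ep^{3/5}$ and
\begin{equation}\label{eq:mod}
16G\alpha_1=\la D,S_1\ra+O((\zeta+\ep)\eta),\qquad16m_k\alpha_k=\la D,S_k\ra+O(\ep\eta)\quad(k=2,3).
\end{equation}
\end{lemma}

\begin{proof}
By continuity, we may assume $\fg\le\ep^{3/5}$ and improve this bound.

\step{1} (modulation equations). By \eqref{eq:P},
\begin{equation}\label{eq:g}
g_{tt}+\cL g+\mathcal N=f-\sum_k\alpha_kS_k,\qquad f:=D-wS_{11}-\sum_{k=2}^3\dot a_k^2S_{kk},
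\end{equation}
where $\|\mathcal N\|\lesssim\fg^2$. From \eqref{eq:energy} and \eqref{eq:h} we get
\begin{equation}\label{eq:w}
|w|\lesssim O^*(\ep)+\zeta\fg+\fg^2,\qquad|\dot{\boldsymbol a}|^2\lesssim\zeta+O^*(\ep).
\end{equation}
Pair \eqref{eq:g} with $S_k$. Differentiating \eqref{eq:orth} gives $|\la g_{tt},S_k\ra|\lesssim(|\dot a_k|+|\ddot a_k|)\fg$. Since $\cL S_k=-\partial_{a_k}(S_{xx}-W'(S))$, we have $\|\cL S_k\|\lesssim\delta_{k1}\zeta+O^*(\ep)$. By Lemma~\ref{lem:int},
\[
\la f,S_k\ra=\la D,S_k\ra+O(\delta_{k1}\zeta^{1/2}|w|)+O^*(\ep)(|w|+\ep).
\]
These estimates and \eqref{eq:w} first give
\begin{equation}\label{eq:alpha}
|\alpha|\lesssim O^*(\ep)+(|\dot{\boldsymbol a}|+\zeta)\fg+\fg^2,
\end{equation}
and then \eqref{eq:mod}. Since $\dot w=2\dot a_1\alpha_1$, we also have
\begin{equation}\label{eq:f}
\|f\|\lesssim O^*(\ep)+|w|,\qquad\|f_t\|\lesssim|\dot{\boldsymbol a}|\,(O^*(\ep)+|w|+|\alpha|).
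\end{equation}

\step{2} (the functional). Let $\chi$ be an even cut-off, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For a large constant $R$, set
\[
b:=\sum_k\dot a_k\Big(\chi\Big(\frac{x-a_k}R\Big)-\chi\Big(\frac{x+a_k}R\Big)\Big),\qquad
\cE:=Q+C_0\zeta\|g\|^2+\int b\,g_tg_x-\la f,g\ra+\ep^{4/3}.
\]
We have $|b|\lesssim\zeta^{1/2}|a_1|/R+o(1)\lesssim1/R$, and $|\la f,g\ra|\lesssim O^*(\ep)\fg+\zeta\fg\|g\|+\fg^3$. So, by \eqref{eq:coer} and after enlarging $C_0$, $\cE$ is comparable to $\fg^2+\ep^{4/3}$, uniformly for large $R$.

From \eqref{eq:g} and integration by parts,
\begin{align*}
\dot\cE={}&\frac12\int W'''(S)(S_t+bS_x)g^2+\int b_t\,g_tg_x-\frac12\int b_x\big(g_t^2+g_x^2-W''(S)g^2\big)+C_0\frac d{dt}\big(\zeta\|g\|^2\big)\\
&-\Big\la\mathcal N+\sum_k\alpha_kS_k,\ g_t+bg_x\Big\ra+\la f,bg_x\ra-\la f_t,g\ra .
\end{align*}
If $|a_1|\ge3R$, the six cut-offs have disjoint supports and $|S_t+bS_x|\lesssim\e^{-R}|\dot{\boldsymbol a}|$. Otherwise $|S_t+bS_x|\lesssim|\dot{\boldsymbol a}|\le C_R\zeta$. Moreover $|b_x|\lesssim|\dot{\boldsymbol a}|/R$ and $|b_t|\lesssim\zeta+|\alpha|+|\dot{\boldsymbol a}|^2$. This bounds the first line.

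By \eqref{eq:orth} and \eqref{eq:f}, the second line is at most
\[
C\fg^3+C|\dot{\boldsymbol a}|\,(O^*(\ep)+|w|+|\alpha|)\,\fg .
\]
Inserting \eqref{eq:w} and \eqref{eq:alpha}, we arrive at
\[
|\dot\cE|\le\big(C|\dot{\boldsymbol a}|/R+C_R\zeta+C\ep^{3/5}\big)\,\cE,
\]
with $C$ independent of $R$. Lemma~\ref{lem:in} gives $\cE(t_0)\lesssim\ep^{4/3}$. By Gronwall's inequality and \eqref{eq:H}, $\fg^2\le C_R\,\ep^{4/3-CC_1/R}$. For $R$ large, this is $o(\ep^{6/5})$.
\end{proof}

\subsection{Convergence to the limit system}
\begin{lemma}\label{lem:approx}
Under \eqref{eq:H} the following holds.
\begin{enumerate}
\item[(a)] $\xi=O(\ell^{-2})$, $\xi'=o(1)$ and $mY''=z\e^{-Y}-1+O(\ell^{-2})$.
\item[(b)] If $z\ge1/C_1$, then $y''=-\e^{-2y}+V'(Y-y)+O(\ell^{-2})$.
\item[(c)] If $0\le z\le C_1$, then $z'^2=\Phi(z,Y,Y')+o(1)$.
\item[(d)] After $a_1$ becomes negative, it decreases to a minimum not exceeding $-\ell/4$ and then increases back to $0$, unless $t_1$ is reached first. This excursion lasts $o(1)$ in the time $s$, and $z=o(1)$ throughout. Its contribution to the integral in \eqref{eq:H} is bounded independently of $C_1$.
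\end{enumerate}
\end{lemma}

\begin{proof}
We have $z'^2=\dot a_1^2/\zeta=1+(\ep+z^2)\,w/\ep$. Put
\[
I_\xi:=\tfrac{m-1}{2m}\xi'^2+\Lambda V(\xi).
\]
By \eqref{eq:energy}, \eqref{eq:h} and Lemma~\ref{lem:energy},
\begin{equation}\label{eq:w2}
\frac{Gw}{2\ep}=h-\frac m2Y'^2-V(r)-I_\xi-\Lambda(a_1)_-+O\big(\Lambda\zeta^{1/4}+\Lambda\mathbf 1_{a_1<0}+\eta+\zeta\ep^{-2/5}\big).
\end{equation}
Since $C-|a_1|\lesssim\zeta^{1/4}$, this gives $w/\ep\lesssim1+\Lambda\zeta^{1/4}+\zeta\ep^{-2/5}$ for either sign of $a_1$. Hence $z'^2\lesssim1+z^2$, and so $|q|+|q'|\lesssim1$.

By \eqref{eq:mod} and Lemma~\ref{lem:int},
\[
mY''=q-1+O(\eta),\qquad I_\xi'=-\tfrac{m-1}m\,\xi'\,\big(q-1+O(\eta)\big).
\]
Integrate the second identity by parts, over an interval of length $O(\ell)$, and use $|\xi|\lesssim(I_\xi/\Lambda)^{1/2}$ and Lemma~\ref{lem:in}. We get
\[
\sup I_\xi\lesssim\ep^{1/3}+\eta\ell+\ell\,(\sup I_\xi/\Lambda)^{1/2}.
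\]
So $I_\xi\lesssim1/\ell$, which proves (a).

In (b) we have $\zeta\lesssim\ep$ and $\ep y''=\tanh a_1\,\ddot a_1+\zeta\dot a_1^2$, so the claim follows from \eqref{eq:mod} and Lemma~\ref{lem:int}. For (c), multiply \eqref{eq:w2} by $2(\ep+z^2)/G$, and use $\zeta=\ep/(\ep+z^2)$, $|G-1|\lesssim\zeta^{1/2}$ and (a).

We turn to (d). If $-\ell/4\le a_1\le0$, then $\zeta\ge\sqrt\ep$, and $z'^2=1+o(1)$ by \eqref{eq:w}. If $a_1\le-\ell/4$, then \eqref{eq:w2} gives $0\le\dot a_1^2\le2\zeta-c\mu\ell$. In both cases $\zeta\gtrsim\mu\ell=\ep\ell^4$. So $|z|\lesssim\ell^{-2}$ and $|a_1|\le\ell/2$.

By \eqref{eq:mod}, $|\alpha_1|\lesssim\mu+\zeta\eta=o(\zeta)$. Thus $\ddot a_1\ge\zeta/2$ whenever $a_1\le-1$. This gives the stated monotonicity, and also $\int\zeta\,dt\lesssim1$. If $a_*$ is the lowest value of $a_1$, then $\dot a_1^2\gtrsim\e^{2a_1}-\e^{2a_*}$ for $a_1\le-1$. The duration in $t$ is therefore $O(\e^{-a_*})=O(\ep^{-1/2}\ell^{-2})$.
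\end{proof}

\begin{proposition}\label{prop:conv}
Let $\ep\to0$ and $\nu\to\nu_0>0$. With a suitable origin of $s$, the following holds for any $\bar s$ which is not a bounce time of $\Gamma_{\nu_0}$. For small $\ep$ the decomposition exists for $s\le\bar s$, and $\fg\le\ep^{3/5}$ from the time $t_0$ until $\bar s$. The functions $(z,Y,Y')$ converge locally uniformly to those of $\Gamma_{\nu_0}$. Up to the time $\bar s$, $\phi$ and $\Gamma_{\nu_0}$ have the same number of bounces.
\end{proposition}

\begin{proof}
Choose $z_0>0$ so small that $\Phi\ge\frac12$ along $\Gamma_{\nu_0}$ whenever $s\le\bar s$ and $z\le2z_0$. Let $C_1$ be large in terms of $z_0$ and of $\Gamma_{\nu_0}$ on $(-\infty,\bar s]$. We work on the maximal interval on which \eqref{eq:H} holds.

Fix a large $L$. While $y\ge L$, define $\Pi$ and $\rho$ from $(y,Y)$ as in Section~\ref{sec:ode}. By Lemma~\ref{lem:approx}(a),(b), $\Pi'=-u+O(\ell^{-2})$ and $|\rho'|\le u+O(\ell^{-2})$. Starting from Lemma~\ref{lem:in}, a continuity argument shows that $y'\le-\nu/2$, that this phase lasts $O(\ell)$, and that
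\[
\rho+|\Pi+(m+1)\nu|\lesssim\e^{-2y}+o(1).
\]
Choose the origin of $s$ so that $y$ reaches $L$ at the same time as along $\Gamma_{\nu_0}$. Any limit of $(y,Y)$ solves \eqref{eq:ode} for all earlier times, and obeys the last bound without the $o(1)$. By uniqueness, it is $\Gamma_{\nu_0}$.

The remaining time interval is bounded and splits into finitely many pieces of three kinds.
\begin{itemize}
\item Where $z\ge z_0/2$, (a) and (b) form an $o(1)$ perturbation of \eqref{eq:ode}.
\item Where $0\le z\le z_0$, $z'$ keeps its sign, and (a) and (c) form an $o(1)$ perturbation of the Lipschitz system \eqref{eq:z}.
\item Where $z<0$, (a) and (d) show that $s$, $Y$ and $Y'$ change by $o(1)$, and the piece ends with $z'>0$.
\end{itemize}
Gronwall's inequality on each piece gives the convergence.

We check that \eqref{eq:H} holds with strict inequalities. For the first three conditions this follows from the convergence, from (a) and (d), and from $y\ge-\ell/2$. The total variation of $\boldsymbol a$ is $O(\ell)$. The set $\{z\ge z_0\}$ contributes $o(1)$ to $\int\zeta\,dt$. Each crossing of $\{0\le z\le z_0\}$ contributes $O(\int\sqrt\ep\,(\ep+z^2)^{-1}dz)=O(1)$, and (d) covers the set $\{z<0\}$. These bounds do not depend on $C_1$, so the maximal interval reaches $\bar s$.

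Finally, $\phi(t,0)=2\pi-4\arctan(\sinh a_1)+o(1)$. It exceeds $3\pi$ only during the excursions in (d), and does so in each of them. It stays above $\pi$ throughout an excursion, and is below $\pi$ at some time before each. So each excursion counts as exactly one bounce.
\end{proof}

\subsection{Escape}
On an infinite time interval, the radiation is only known to be small in the energy norm. We must exclude that it eventually pulls the kinks back. We do so by showing that their distance is an almost convex function of time.

\begin{proposition}\label{prop:esc}
Let $0<\delta<\sigma/4$ and $C_3>0$. If $L$ is large and then $\ep$ is small, the following holds. Suppose that Lemma~\ref{lem:sep} applies for $s\in[L,2L]$, and that $|Z(s)-\sigma s|\le C_3$ there. Then it applies for all $s\ge L$, and $Z(s)\ge(\sigma-\delta)s$.
\end{proposition}

\begin{proof}
Suppose that $y(s)\ge\sigma s/2$ on $[L,\bar s]$. Since $y=Z+O(1)$ by \eqref{eq:sep}, it suffices to prove $Z(s)\ge(\sigma-\delta)s$ on this interval. The constants below do not depend on $L$, $\bar s$ or $\ep$.

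For $|x|\le y$ we have $|S|+|S_x|+|S_t|\lesssim\sqrt\ep\,\e^{|x|-y}$. So \eqref{eq:sep} shows that $\fe$ is comparable to $\phi_t^2+\phi_x^2+\phi^2$ there, and
\begin{equation}\label{eq:centre}
\int_{|x|\le y}\fe\,dx\lesssim\ep .
\end{equation}

\step{1} (the stress function). Let $t_L$ be the time at which $s=L$, and define
\[
A(t,x):=\int_{t_L}^t\int_0^\infty\mathfrak p\,dx'dt'+\int_0^x(x-x')\,\fe(t,x')\,dx'.
\]
Since $\phi$ is even, $A_{xx}=\fe$ and $A_{tt}=\mathfrak s$. By \eqref{eq:mom},
\begin{equation}\label{eq:F}
F(s):=\frac{A(t,0)}{8(m+1)}=Z(s)-Z(L)+O(\sqrt\ep\,s).
\end{equation}
Equation \eqref{eq:csf} gives
\begin{equation}\label{eq:improved}
\partial_t^2\big(A-\tfrac14\phi^2\big)=\phi_x^2+\tfrac12\phi W'(\phi)-W(\phi)-\tfrac14\partial_x^2(\phi^2),
\end{equation}
and $\frac12\phi W'(\phi)-W(\phi)=O(|\phi|^3)$.

\step{2} (almost convexity). Let $T=2^jL$ with $2T<\bar s$, and let $s\in[T,\min(4T,\bar s)]$. Put $\lambda:=T^{3/10}$ and $\beta:=\ep T^{-9/10}$. Let $\varphi_\lambda$ be an even, non-negative mollifier in $x$ at scale $\lambda$, supported in $[-\lambda,\lambda]$. Set
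\[
B:=\varphi_\lambda*\big(A-\tfrac14\phi^2\big),\qquad \mathcal M(t):=\max_{|x|\le\sigma T/4}\big(B(t,x)-\beta x^2\big).
\]
By \eqref{eq:centre}, $|B(t,x)-A(t,0)|\lesssim\ep(|x|+\lambda)$ in this range. So any maximiser $x_t$ satisfies $|x_t|\lesssim T^{9/10}$, and
\begin{equation}\label{eq:MA}
|\mathcal M(t)-A(t,0)|\lesssim\ep T^{9/10}.
\end{equation}
For large $L$, the points $x_t\pm4\lambda$ are admissible in the maximum. Therefore
\[
B(t,x_t+4\lambda)+B(t,x_t-4\lambda)-2B(t,x_t)\le32\beta\lambda^2 .
\]
Since $A_{xx}=\fe\ge0$, the contribution of $A$ to the left side is at least $2\lambda\int_{|x-x_t|\le\lambda}\fe$. The contribution of $\phi^2$ is $O(\ep/\lambda)$ by \eqref{eq:centre}. As $\beta\lambda^2=\ep/\lambda$, we obtain
\[
\int_{|x-x_t|\le\lambda}\fe\lesssim\ep T^{-3/5},\qquad\text{hence}\qquad\sup_{|x-x_t|\le\lambda}|\phi|\lesssim\sqrt\ep\,T^{-3/10}.
\]
By \eqref{eq:improved},
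\[
B_{tt}(t,x_t)\ge-C\big(\sqrt\ep\,T^{-3/10}+\lambda^{-2}\big)\lambda^{-1}\ep T^{-3/5}\ge-C\ep T^{-6/5}.
\]
The function $t'\mapsto B(t',x_t)-\beta x_t^2$ touches the continuous function $\mathcal M$ from below at $t'=t$. Hence $\mathcal M+C\ep T^{-6/5}t^2$, minus any affine function, has no interior local maximum, so it is convex. Recall that $ds=\sqrt\ep\,dt$. With \eqref{eq:MA}, this shows that on $[T,\min(4T,\bar s)]$ the function $F$ is within $O(T^{9/10})$ of a convex function.

\step{3} (summation). Let $\sigma_j:=(F(2T)-F(T))/T$ for $T=2^jL$. By Step 2,
\[
F(s)-F(2T)\ge\sigma_j(s-2T)-CT^{9/10},\qquad 2T\le s\le\min(4T,\bar s).
\]
In particular $\sigma_{j+1}\ge\sigma_j-C(2^jL)^{-1/10}$ if $4T\le\bar s$. By the hypothesis and \eqref{eq:F}, $\sigma_0\ge\sigma-C/L-C\sqrt\ep$. Summing over $j$ and using \eqref{eq:F} again, we find
\[
Z(s)\ge\big(\sigma-CL^{-1/10}-C\sqrt\ep\big)s\qquad\text{on }[L,\bar s].\qedhere
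\]
\end{proof}

\subsection{Conclusions}
\begin{proof}[Proof of Theorem~\ref{thm:pde}]
The functions $n$ and $\sigma$ are continuous on $I$, by Lemma~\ref{lem:flow}. By compactness, it suffices to treat a sequence $\ep\to0$, $\nu\to\nu_0\in I$, and we may take $\delta$ small.

Along $\Gamma_{\nu_0}$, the quantities $Z-\sigma(\nu_0)s$ and $r$ are bounded for large $s$. So for any large $L$, Proposition~\ref{prop:conv} shows that $\phi$ has $n(\nu_0)$ bounces up to $s=2L$, and that it satisfies the hypotheses of Proposition~\ref{prop:esc} with $C_3$ independent of $L$. Hence \eqref{eq:sep} holds for all $s\ge L$, and $Z(s)\ge(\sigma(\nu_0)-\delta/2)s$.

In particular $\phi(t,0)$ remains small, there is no further bounce, and $\|g\|_{H^1}\lesssim\sqrt\ep$. Since $X(t)=Z+O(\ell)$, the lower bound on $v_-$ follows. As $t\to\infty$ we have $\zeta\to0$. So \eqref{eq:coer}--\eqref{eq:ce} and \eqref{eq:h} give $\limsup\dot Z^2\le\ep(\nu^2+o(1))$, which is the upper bound on $v_+$.
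\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $m$ and a threshold of level $a$ from Theorem~\ref{thm:ode}, and set $n_0:=2a$. Given $N$, that theorem provides reversible speeds
\[
\nu_1<\nu_1'<\dots<\nu_N<\nu_N',\qquad n(\nu_j)=n_0,\qquad n_0+N<n(\nu_j')<\infty .
\]
At each of them $\sigma(\nu)=\nu>0$. By Lemma~\ref{lem:flow}, they have disjoint compact neighbourhoods on which $n$ is constant and $\sigma(\nu)\ge(1-\frac1{2N})\nu$. Apply Theorem~\ref{thm:pde} on these $2N$ intervals, with $\delta$ equal to their smallest element divided by $2N$. Their interiors, multiplied by $\sqrt\ep$, are the required intervals.
\end{proof}

\end{document}
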